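\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{externaltheorem}{External theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\title[Boundedness and completeness of Newton's equation]{The global converse of the Lagrange--Dirichlet theorem and completeness of Newton's equation with semialgebraic potentials}
\author{Claude}
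\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 70H14; Secondary 34C11, 37J25, 12H05, 14P10}
\keywords{Newton equation, polynomial potential, Lagrange stability, complete flow, Hardy field, non-oscillating motion}
\begin{document}

\begin{abstract}
We prove that all solutions of \(\ddot q=-\nabla U(q)\), with \(U\) a polynomial in any number of variables, are bounded if and only if \(U\to+\infty\) at infinity. All solutions exist for all time if and only if \(U\ge-C(1+|q|^2)\) for some \(C\). Corresponding criteria hold for every semialgebraic potential under semialgebraic holonomic constraints, with arbitrary singular sets. No nondegeneracy is assumed.

The escaping motions come from a general theorem: a cohomologically nontrivial approximate solution over a Hardy field is asymptotic to an exact non-oscillating solution. Approximate solutions branch at boundedly many scales, and local cohomology selects a branch which continues. Below the last branching, a Kakutani theorem for differential inclusions over maximal Hardy fields gives the exact solution.
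\end{abstract}
\maketitle

\section{Introduction}
We settle two global questions about Newton's equation with algebraic data: when all motions are bounded, and when all motions exist for all time. Let \(M\subset\R^n\) be a semialgebraic \(C^3\) submanifold of positive dimension, not necessarily closed, and let \(U:M\to\R\) be semialgebraic of class \(C^2\). A \emph{motion} is a curve in \(M\) satisfying
\begin{equation}\label{eq:newton}
 P_q\ddot q=-\nabla U(q),
\end{equation}
where \(P_q\) is the orthogonal projection onto \(T_qM\) and \(\nabla\) is the gradient on \(M\). For open \(M\) this reads \(\ddot q=-\nabla U(q)\). After the masses are absorbed into the coordinates, the setting includes finite systems of particles with algebraic constraints and with polynomial, Coulomb or Lennard-Jones interactions.

Conservation of energy confines a motion to a sublevel set of \(U\) and bounds its speed. This is the argument of the Lagrange--Dirichlet theorem, and it gives classical sufficient conditions for boundedness and for completeness. We show that both conditions are necessary.

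\begin{theorem}\label{thm:main}
Let \(M\) and \(U\) be as above.
\begin{enumerate}
\item[(a)] Every motion stays in a compact subset of \(M\) if and only if every set \(\{U\le c\}\) is compact.
\item[(b)] Every motion extends to all \(t\in\R\) if and only if
\begin{align}
 &U(q)\to+\infty\quad\text{as }q\to q_0,
   \text{ for every }q_0\in\overline M\setminus M,\label{eq:barrier}\\
 &U(q)\ge-C(1+|q|^2)\quad\text{on }M,\text{ for some }C>0.\label{eq:quadratic}
\end{align}
\end{enumerate}
In particular, for a polynomial \(U\) on \(\R^n\), all motions are bounded exactly when \(U\to+\infty\) at infinity, and the flow is complete exactly when \eqref{eq:quadratic} holds.
\end{theorem}

The escape takes place at the rate of the radial model. Suppose that \eqref{eq:barrier} holds and that some sublevel set is unbounded. After subtracting a sufficiently large constant from \(U\),
\begin{equation}\label{eq:mu}
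 \mu(r):=\min\{U(q):q\in M,\ |q|=r\}\sim-\alpha r^p
 \quad(r\to\infty),\qquad \alpha>0,\quad p\ge0.
\end{equation}

\begin{theorem}\label{thm:rate}
In this situation, let \(R>0\) solve \(\dot R=\sqrt{2\alpha}\,R^{p/2}\), with \(R\to\infty\) as \(t\uparrow t_*\le+\infty\). There are a motion \(q\) and a unit vector \(u\) such that
\begin{equation}\label{eq:asymptotic}
 q(t)/R(t)\longrightarrow u,\qquad
 \dot q(t)/\dot R(t)\longrightarrow u\qquad(t\uparrow t_*).
\end{equation}
Every semialgebraic function of \((t,q,\dot q)\) has constant sign along this motion for \(t\) near \(t_*\).
\end{theorem}

The region in which energy permits an escape may be a curved valley, narrowing at infinity, which the leading homogeneous part of \(U\) does not detect. Transverse oscillations gain energy as such a valley narrows. One therefore expects typical motions to turn back, and the task is to find an exceptional one.

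The criteria of Theorem~\ref{thm:main} do not depend on the masses. They are first-order statements about the coefficients, so by Tarski's theorem boundedness and completeness are algorithmically decidable for data with rational coefficients. The word \emph{semialgebraic} cannot be replaced by \emph{analytic}: for \(U(x)=x^4\sin x\) on \(\R\), all motions are bounded although \eqref{eq:quadratic} fails. We do not prescribe the energy of the escaping motion.

\subsection{Related results}
Sufficient conditions for completeness of the type \eqref{eq:quadratic} go back to Gordon \cite{Gordon} and to Weinstein and Marsden \cite{WM}. With one degree of freedom, necessity follows by quadrature. In higher dimension, the classical method starts from a self-similar solution of a quasihomogeneous truncation and continues it by an asymptotic series; see Kozlov and Palamodov \cite{KP} and Kozlov and Furta \cite{KF}. It requires the descent of \(U\) to be visible in that truncation. Flores and S\'anchez \cite{FS} prove incompleteness for time-dependent harmonic polynomials of degree at least three in the plane, which is the polynomial case of the Ehlers--Kundt conjecture. Cairo \cite{Cairo} has disproved the unrestricted conjecture. We know of no earlier necessary and sufficient condition, for either property, which covers all polynomial potentials.

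Our starting point is Yuan's solution \cite{Yuan} of Arnold's local problem: a non-minimal critical point of an analytic potential on \(\R^n\) is the limit of a nonconstant motion. We take from that paper the idea of replacing the inertial term by a linear forcing and a quadratic term whose coefficient is matched to the size of the correction. Yuan's minimum comparisons use the fact that this coefficient increases as the corrections become smaller. At infinity it first decreases, and minimality is then lost. Our argument also recovers the local statement for semialgebraic data (Remark~\ref{rem:local}), but not for general analytic germs.

The main external input is the work of Aschenbrenner, van den Dries and van der Hoeven on maximal Hardy fields \cite{ADHbook,ADHmax}. Theorem~\ref{thm:fixed} is a form, for systems, of the differential intermediate value property established in \cite{vdH,ADHmax}. The first step of Proposition~\ref{prop:walls} is a quantitative Sard estimate in the spirit of \cite{YC}. The groups of Section~\ref{sec:cohomology} are modelled on stalks and costalks of sheaves of vanishing cycles \cite{KS}, although no microlocal theory is used.

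\subsection{Construction and proof structure}
We work in a maximal Hardy field \(K\), whose elements are non-oscillating germs of functions of time. For a center \(y\in K^n\) and a scale \(\rho>0\), the equation \(q''+\nabla V(q)=0\) is approximated, within distance \(O(\rho)\) of \(y\), by the critical point equation of
\[
 J_{y,\rho}(q)=V(q)+y''\cdot(q-y)+\frac{\rho''}{2\rho}\,|q-y|^2 .
\]
For \(\rho=t^b\) one has \(\rho''/\rho=b(b-1)t^{-2}\), which turns around at \(b=1/2\). A minimum at one scale may therefore become a saddle at a smaller one. The Brouwer degree is not an adequate substitute for minimality, since the cross-section of a valley can have zero Euler characteristic. We propagate the nonvanishing of local cohomology instead.

Three facts organize the proof. First, a center sees approximate solutions at only boundedly many distances, called its walls. Second, nonzero cohomology passes from a scale to the next wall, and localizes there at a point. Together these lead to a ball in which approximate solutions no longer branch. Third, in such a ball one can solve for the center and the scale simultaneously by a fixed point theorem. The scale of the fixed point is forced to be zero, so its center is an exact solution.

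Section~\ref{sec:hardy} proves the fixed point theorem, and Section~\ref{sec:scales} bounds the number of walls. Sections~\ref{sec:cohomology}--\ref{sec:continuation} treat the cohomology and its continuation. Section~\ref{sec:realization} proves the general realization theorem, which allows time-dependent potentials and constraints. Section~\ref{sec:proof} deduces Theorems~\ref{thm:main} and~\ref{thm:rate}, and Section~\ref{sec:example} gives an example.

\section{Hardy fields and differential fixed points}\label{sec:hardy}

\subsection{Semialgebraic sets over a Hardy field}
A Hardy field is a field of germs of real functions at \(t=+\infty\) which is closed under \({}'=d/dt\). Fix a maximal one, \(K\). It contains \(\R(t)\), is real closed, and is closed under \(\exp\), \(\log\) and integration \cite{Rosenlicht}. Its elements are eventually monotone and of constant sign. We write \(f\preceq g\), \(f\prec g\) and \(f\asymp g\) for \(f=O(g)\), \(f=o(g)\) and \(f\preceq g\preceq f\), and apply this notation to vectors through their norms.

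A semialgebraic set over \(K\) is the germ of a family of real semialgebraic sets, obtained by evaluating its coefficients at \(t\). By quantifier elimination, a first-order statement about ordered fields holds in \(K\) if and only if it holds in \(\R\) for all large \(t\). The words closed, bounded and \(C^2\) refer to the ordered field \(K\). We use cell decomposition, semialgebraic choice, Sard's theorem and Hardt triviality as in \cite{BCR}. We also use Puiseux's theorem with parameters \cite{Pawlucki}: near \((z_0,0)\), for generic \(z_0\), a nonvanishing real semialgebraic function of \((z,r)\), \(r>0\), has the form \(A(z)r^\nu(1+O(r^c))\), with \(A\ne0\) analytic, \(\nu\in\Q\) and \(c>0\).

\begin{lemma}\label{lem:overspill}
\textup{(i)} A semialgebraic subset of \(K\) which contains all large real numbers contains an interval \([m_0,L_0]\) with \(m_0\in\R\) and \(L_0\succ1\), \(L_0>0\).

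\textup{(ii)} If \(\phi:K\to K\) is semialgebraic, then \(\phi(m)\asymp\phi(\tilde m)\) for all sufficiently large real \(m,\tilde m\).
\end{lemma}
\begin{proof}
The set in (i) is a finite union of points and intervals, one of which contains all large reals. In (ii), \(\phi\) satisfies a nontrivial equation \(\sum_jc_j(m)\phi(m)^j=0\) with \(c_j\in K[m]\). The \(\asymp\)-class of \(c_j(m)\) is the same for all but finitely many real \(m\). Two terms of the sum must have the same order, so \(\phi(m)\) lies in finitely many classes. Since \(|\phi|\) is monotone on the large reals, the class is eventually constant.
\end{proof}

\subsection{The external theorem and a Kakutani theorem}
\begin{externaltheorem}[Aschenbrenner--van den Dries--van der Hoeven]
Let \(F\supset K\) be an ordered differential field extension, and let \(\mathcal O\) be a convex subring of \(F\) with \(\mathcal O\cap K=\{f\in K:f\preceq1\}\). Suppose that, whenever \(f\in\mathcal O\) and \(g>\mathcal O\), one has \(g'>0\) and \(f'g/g'\) lies in the maximal ideal of \(\mathcal O\). Then every finite system of polynomial differential equations and inequalities over \(K\) which has a solution in \(F\) has a solution in \(K\).
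\end{externaltheorem}

The hypothesis says that \(F\) is a pre-\(H\)-field, so it extends to an \(H\)-field \cite[Section~10.5]{ADHbook}. Maximal Hardy fields are \(H\)-closed by the main theorem of \cite{ADHmax}, and \(H\)-closed fields are existentially closed among \(H\)-fields \cite[Section~16.2]{ADHbook}.

\begin{theorem}[Differential fixed points]\label{thm:fixed}
Let \(B\subset K^d\) be nonempty, closed, bounded, convex and semialgebraic. Let \(T\) assign a nonempty convex subset of \(B\) to each point of \(B\times(K^d)^\ell\), and suppose that its graph is closed and semialgebraic. Then some \(y\in B\) satisfies
\[
 y\in T(y,y',\ldots,y^{(\ell)}).
\]
\end{theorem}
\begin{proof}
For \(f\in K\) and positive \(A\succ1\) we have
\begin{equation}\label{eq:axioms}
 |f|<1\Rightarrow f'^2\le|f|,\qquad
 |f|<A\Rightarrow|f'|\le2A',\qquad
 f>A\Rightarrow 2Af'\ge A'f .
\end{equation}
Indeed, in the first case \(\sqrt{|f|}\preceq1\), so its derivative tends to zero. In the other cases \(2A\pm f\) and \(f^2/A\) tend to \(+\infty\), so they increase. The second argument also applies when \(|f|=A\). Hence there are boxes \(B_1,B_2,\ldots\) such that, with \(B_0=B\), differentiation maps \(B_j\) into \(B_{j+1}\).

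Introduce vector variables \(Y_0,Y_1,\ldots\), and extend the derivation to \(K(Y_0,Y_1,\ldots)\) by \(Y_j'=Y_{j+1}\). Impose on these variables the condition \(Y_0\in T(Y_0,\ldots,Y_\ell)\). For every quotient \(f=P/Q\) of polynomials and every \(A\), impose also that \eqref{eq:axioms} holds if \(Q\ne0\). All these conditions are semialgebraic over \(K\). We claim that any finite number of them can be satisfied in \(K\).

Choose \(N\ge\ell\) such that the polynomials \(P,Q\) concerned involve only \(Y_0,\ldots,Y_N\). Write
\[
 f'=f^\partial+\sum_{j=0}^N\frac{\partial f}{\partial Y_j}\cdot Y_{j+1},
\]
where \(f^\partial\) comes from differentiating the coefficients. Replace the displayed factors \(Y_{j+1}\) by independent variables \(\eta_j\). For \(\mathbf y\in B_0\times\cdots\times B_N\), let \(\mathcal K(\mathbf y)\) be the set of \(\eta\in B_1\times\cdots\times B_{N+1}\) satisfying the chosen implications. The premises are open conditions on \(\mathbf y\), and the conclusions are weak inequalities, convex in \(\eta\). Thus \(\mathcal K\) has closed graph and convex values. By the chain rule, \(\mathcal K(\mathbf y)\) contains \((y_0',\ldots,y_N')\). Kakutani's theorem \cite{Kakutani} holds for semialgebraic data over \(K\) by transfer. Apply it to
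\[
 (\mathbf y,\eta)\longmapsto
 T(y_0,\ldots,y_\ell)\times\{(\eta_0,\ldots,\eta_{N-1})\}\times\mathcal K(\mathbf y).
\]
At a fixed point \(y_{j+1}=\eta_j\) for \(j<N\). Setting \(y_{N+1}=\eta_N\) proves the claim.

By the compactness theorem, some sequence \((y_j)\) in a real closed extension of \(K\) satisfies all the conditions. The first implication shows that a polynomial vanishing at this sequence has vanishing derivative there. Hence \(F=K(y_0,y_1,\ldots)\) is an ordered differential field with \(y_j'=y_{j+1}\), and \eqref{eq:axioms} holds for all \(f\in F\). Let \(\mathcal O\) consist of those \(f\) with \(|f|<A\) for every positive \(A\succ1\) in \(K\). This is a convex subring with the required trace on \(K\). If \(g>\mathcal O\), then \(g>A\) for some such \(A\), whence \(g'/g\ge A'/(2A)>0\). For \(f\in\mathcal O\) we have \(|f'|\le2(\log\log A)'\), so
\[
 |f'g/g'|\le4/\log A .
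\]
The external theorem now transfers the solution \(y_0\) from \(F\) to \(K\).
\end{proof}

\section{Scales, quasi-solutions and walls}\label{sec:scales}

\subsection{Negligible quantities}
A \emph{scale} is a positive element \(\rho\in K\). Put \(\Lambda_\rho=\rho''/\rho\), and choose a primitive \(\sigma\) of \(\rho^{-2}\) which tends to \(+\infty\) or to \(0\). The \emph{type} \(\iota=\iota(\rho)\) is \(+1\) in the first case and \(-1\) in the second. Define
\[
 \NN_\rho=\Bigl\{f\in K:\int^\infty|\sigma f|\,dt<\infty\Bigr\}.
\]
This is a convex additive subgroup of \(K\). Its elements are \emph{negligible} at \(\rho\), and the positive elements outside it are \emph{active}. The type and \(\NN_\rho\) depend only on the \(\asymp\)-class of \(\rho\). For \(L>0\) put \(\Delta(L)=\rho^2(\Lambda_{L\rho}-\Lambda_\rho)\).

\begin{lemma}\label{lem:negligible}
\begin{enumerate}
\item[(i)] If \(w\) is negligible and \(e\) is active, there is a positive \(L\succ1\) such that \(Lw\) is negligible and \(e/L\) is active.
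\item[(ii)] \(\NN_\rho=\{\rho(h''-\Lambda_\rho h):h\preceq\rho\}\).
\item[(iii)] If \(\rho\preceq\rho_0\), then \(\rho^{-1}\NN_\rho\subset\rho_0^{-1}\NN_{\rho_0}\). In particular \(\NN_\rho\subset\NN_{\rho_0}\).
\item[(iv)] Suppose \(L\not\asymp1\) and \(\iota(L\rho)=\iota(\rho)\). Then \(|\Delta(L)|\) is active, while \(\min(L,1/L)^\gamma\Delta(L)\) is negligible for every real \(\gamma>0\).
\item[(v)] Given an active \(e\) and a positive \(L_0\succ1\), there is \(L\succ1\), \(0<L\le L_0\), such that \(-\iota\Delta(L)\) and \(\iota\Delta(1/L)\) are active and less than \(e\).
\end{enumerate}
\end{lemma}
\begin{proof}
Put \(s=\iota\log|\sigma|\), so that \(s\to+\infty\), and let \(D=d/ds\). An element \(f\) is negligible exactly when \(\sigma^2\rho^2f\) is integrable with respect to \(ds\). Direct differentiation gives
\begin{equation}\label{eq:liouville}
 \sigma^2\rho^2\cdot\rho(h''-\Lambda_\rho h)=D^2\beta-\iota D\beta,
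 \qquad \beta=h/\rho .
\end{equation}

For (i), note that \(g(\int_s^\infty g)^{-1/2}\) is integrable when \(g>0\) is integrable, and that \(g/\int^sg\) is not integrable when \(g>0\) is not.

If \(\beta\preceq1\), then \(D\beta\) is integrable by monotonicity. It therefore tends to zero, and \(D^2\beta\) is integrable as well. Conversely, if \(g\) is integrable, variation of constants gives an integrable solution of \(D\xi-\iota\xi=g\) in \(K\), and we take \(\beta=\int\xi\,ds\). This proves (ii). For (iii), let \(h\preceq\rho\) and apply (ii) to
\[
 h''-\Lambda_\rho h=(h''-\Lambda_{\rho_0}h)-(h/\rho)(\rho''-\Lambda_{\rho_0}\rho).
\]

For \(L\not\asymp1\) the germ \(z=DL/L\) is not integrable, and \eqref{eq:liouville} gives
\[
 \sigma^2\rho^2\Delta(L)=Dz+z^2-\iota z .
\]
If \(z\succ1\), then \(D(1/z)\to0\), so \(Dz\prec z^2\). If \(z\preceq1\), then \(Dz/z\to0\), since otherwise \(z\) would grow or decay exponentially in \(s\). Hence the right side is \(\asymp z^2+|z|\) unless \(z\to\iota\). In that case \(L=|\sigma|^{1+o(1)}\), and \(L\rho\) has the opposite type. Finally, with \(\beta=\min(L,1/L)^{\gamma/2}\), the germ \((z^2+|z|)\beta^2\preceq(D\beta)^2+|D\beta|\) is integrable. This proves (iv).

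For (v), let \(g=\min(\sigma^2\rho^2e,\,1,\,DL_0/L_0)\), which is not integrable, and take \(L=\int g\,ds\). Then \(0<z\prec g\), and \(\sigma^2\rho^2\Delta(L^{\pm1})\sim\mp\iota z\).
\end{proof}

\subsection{Frozen potentials}
From here to the end of Section~\ref{sec:realization}, \(M\subset K^n\) is a semialgebraic \(C^3\) submanifold and \(V:M\to K\) is semialgebraic of class \(C^2\). We fix a closed bounded semialgebraic set \(W\subset K^n\) such that
\begin{equation}\label{eq:proper}
 W\cap\{V\le c\}\quad\text{is closed for every }c\in K.
\end{equation}
All balls and neighborhoods used below are understood to lie in \(W\). The sets \(W\cap\{|\nabla V|\le c\}\) are also closed. Otherwise, at large \(t\), curve selection would give an arc of finite length in such a set tending to a point outside \(M\). The function \(V\) would be bounded along it, contrary to \eqref{eq:proper}.

The \emph{residual} of \(q\in M\) and the \emph{frozen potential} of a pair \((y,\rho)\), \(y\in K^n\), are
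\[
 \Res(q)=\nabla V(q)+P_qq'',\qquad
 J_{y,\rho}(q)=V(q)+y''\cdot(q-y)+\tfrac12\Lambda_\rho|q-y|^2 .
\]
A \emph{negligible perturbation} is a polynomial of degree at most two in \((q-y)/\rho\) with coefficients in \(\NN_\rho\). Lemma~\ref{lem:negligible}(ii) shows that, for \(q-y\preceq\rho\) and \(z-y\preceq\rho\),
\begin{align}
 &\rho\,|\nabla J_{y,\rho}(q)-\Res(q)|\in\NN_\rho,\label{eq:frozen}\\
 &J_{z,\rho}-J_{y,\rho}\ \text{ is a constant plus a negligible perturbation.}\label{eq:center}
\end{align}

\begin{definition}
A point \(q\in M\) is a \emph{\(\rho\)-quasi-solution} if \(\rho|\Res(q)|\in\NN_\rho\). A scale \(\rho\) is a \emph{wall} of \(y\) if some \(\rho\)-quasi-solution \(q\) satisfies \(|q-y|\asymp\rho\). Walls are counted up to \(\asymp\).
\end{definition}

By Lemma~\ref{lem:negligible}(iii), a \(\rho\)-quasi-solution is a \(\rho_0\)-quasi-solution for every \(\rho_0\succeq\rho\).

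\subsection{Finiteness of walls}
\begin{proposition}\label{prop:walls}
The number of walls of \(y\) is finite and bounded independently of \(y\).
\end{proposition}
\begin{proof}
Put \(f(q)=V(q)+y''\cdot(q-y)\) and
\[
 d(r,\lambda)=r^{-1}\inf\bigl\{|\nabla f(q)+\lambda P_q(q-y)|:q\in M,\ |q-y|=r\bigr\}.
\]
Regard \(y\), \(y''\) and the coefficients of \(M\) and \(V\) as parameters of one real semialgebraic family. The first two steps concern this family over \(\R\). Their constants depend only on the family, so their conclusions transfer to \(K\).

\medskip\noindent
\emph{Approximate multipliers lie near finitely many curves.}
Given \(C>0\), call \(r\) exceptional if, for some \(w>0\), the set \(\{\lambda:d(r,\lambda)<w\}\) contains an interval of length \(Cw\). We show that, for large \(C\), no interval \([r_0,2r_0]\) consists of exceptional radii.

Suppose that one does. Choose \(w(r)\), the intervals \(I(r)\), and points \(q(r,\lambda)\) witnessing \(d(r,\lambda)<w(r)\), semialgebraically in all parameters including \(C\). Their complexity is then independent of \(C\). The function \(w\) varies by at most a factor two on some subinterval of length \(cr_0\), with \(c>0\) uniform. Indeed, after rescaling to \([1,2]\), failure of this assertion would give a one-parameter family \(w_\tau\) with no such subinterval of length \(\tau\); but \(w_\tau(r)\sim A(r)\tau^\nu\) uniformly on some fixed subinterval.

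Let \(\bar w\) be the supremum of \(w\) on the chosen subinterval. Up to a null set, the region \(\lambda\in I(r)\) above it is a union of boundedly many cells on which \(q\) is \(C^1\). On these cells
\begin{equation}\label{eq:contact}
 df+\lambda r\,dr=\bigl(\nabla f+\lambda P_q(q-y)\bigr)\cdot dq .
\end{equation}
Exhaust each cell by compact cells of bounded complexity. Along their boundaries, each coordinate of \(q\) has boundedly many intervals of monotonicity, so \(q\) has total variation \(O(r_0)\). Stokes' theorem gives
\[
 \tfrac12cC\,\bar w r_0^2\le\iint r\,dr\,d\lambda\le C_1\bar w r_0^2,
\]
with \(C_1\) independent of \(C\). This is impossible for large \(C\), which we now fix. The exceptional radii thus lie in boundedly many intervals whose endpoints have ratio at most two.

Let \(\Sigma(r)\) be the finite set of points near which \(d(r,\cdot)\) is neither constant nor continuous and strictly monotone. The closure of every bounded component of \(\{d(r,\cdot)<w\}\) meets \(\Sigma(r)\). Hence, for nonexceptional \(r\),
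\begin{equation}\label{eq:near-curve}
 d(r,\lambda)<w\quad\Longrightarrow\quad\dist(\lambda,\Sigma(r))\le Cw .
\end{equation}

\medskip\noindent
\emph{Power behavior of the curves.}
Apart from boundedly many radii, the sets \(\Sigma(r)\) form boundedly many \(C^2\) graphs \(\lambda(r)\), each either constant or with \(\partial_r\lambda\ne0\). In the second case put \(k=r\,\partial_r\log|r\,\partial_r\lambda|\). For some rational \(\gamma>0\), the inequality \(|k|<\gamma\) never holds throughout an interval \([r_0,r_0/\gamma]\). Otherwise we could choose such intervals semialgebraically in \(\gamma\), and the semialgebraic function
\[
 \frac{|\lambda(r_0/\gamma)-\lambda(r_0)|}{r_0|\partial_r\lambda(r_0)|}
\]
would be asymptotic to \(\log(1/\gamma)\) as \(\gamma\to0\), which is impossible. After discarding boundedly many further intervals of bounded ratio, we are left with boundedly many graphs on each of which \(\lambda\) is constant, or \(k\ge\gamma\), or \(k\le-\gamma\).

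\medskip\noindent
\emph{Counting.}
Return to \(K\), and represent each wall by the distance \(\rho\) from \(y\) to a corresponding quasi-solution. Each discarded interval contains at most one wall. For every other wall, \eqref{eq:frozen} and \eqref{eq:near-curve} give one of the remaining graphs with
\(\rho^2(\Lambda_\rho-\lambda(\rho))\in\NN_\rho\).

Suppose that one graph serves three walls \(\rho_1\succ\rho_2\succ\rho_3\) of the same type. Lemma~\ref{lem:negligible}(iv), applied at both \(\rho_i\) and \(\rho_j\), gives
\[
 \lambda(\rho_i)-\lambda(\rho_j)\sim\Lambda_{\rho_i}-\Lambda_{\rho_j}\ne0
 \qquad(i\ne j).
\]
So \(\lambda\) is not constant. Let \(b=\rho_2|\partial_r\lambda(\rho_2)|\). If \(k\ge\gamma\), integration gives
\(\lambda(\rho_1)-\lambda(\rho_2)\succeq b(\rho_1/\rho_2)^\gamma\) and
\(\lambda(\rho_3)-\lambda(\rho_2)\preceq b\). Therefore
\[
 \rho_2^2(\Lambda_{\rho_3}-\Lambda_{\rho_2})
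 \preceq(\rho_2/\rho_1)^\gamma\rho_2^2(\Lambda_{\rho_1}-\Lambda_{\rho_2}).
\]
By Lemma~\ref{lem:negligible}(iv), the right side is negligible at \(\rho_2\) and the left side is not. The case \(k\le-\gamma\) is the same with \(\rho_1\) and \(\rho_3\) exchanged. Each graph therefore serves at most four walls.
\end{proof}

\section{Local cohomology of frozen potentials}\label{sec:cohomology}

\subsection{Cohomology at a level}
We use \v Cech cohomology with compact supports and rational coefficients. For a locally closed semialgebraic set over \(K\), this means the cohomology of its real fiber at large \(t\). Hardt triviality identifies these groups for all large \(t\), compatibly with any finite diagram of semialgebraic maps. Write
\[
 H(S,g;a,b)=H_c^*\bigl(\{q\in S\cap M:a<g(q)\le b\}\bigr).
\]
This is the compactly supported cohomology of the pair of sublevel sets at \(b\) and \(a\). We repeatedly use the exact sequence of an open subset and its closed complement.

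Fix a scale \(\rho\), a level \(v\in K\), and a bounded locally closed semialgebraic set \(S\). Let \(g\) be continuous and semialgebraic, with closed sublevel sets over \(\overline S\). It is a trivial fibration on \(S\cap M\) over each interval avoiding a finite set of values. Each of these values differs from \(v\) by a negligible or by an active amount. Hence the groups \(H(S,g;v-\epsilon_1,v+\epsilon_2)\), for all sufficiently small active \(\epsilon_1,\epsilon_2\), are identified by inclusions of pairs. Denote the common group by \(h_v(S,g)\).

Suppose that \(|\tilde g-g|\le w\) on \(\overline S\cap M\), with \(w\) negligible. The inclusions
\[
 \{g\le c-w\}\subset\{\tilde g\le c\}\subset\{g\le c+w\}
\]
show that, for all small active \(\epsilon\),
\begin{equation}\label{eq:interleave}
 \text{the identity of }h_v(S,g)\text{ factors through }H(S,\tilde g;v-\epsilon,v+\epsilon).
\end{equation}
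This holds at each large \(t\) even if \(\tilde g\) is merely continuous. If \(\tilde g\) is semialgebraic, symmetry gives an isomorphism \(h_v(S,g)\cong h_v(S,\tilde g)\), natural in \(S\).

Now let \(Q\subset\R^n\) be compact. For a pair \((y,\rho)\) define
\[
 h_v^{+1}(Q)=\varinjlim_{N\text{ closed}}h_v(y+\rho N,J_{y,\rho}),\qquad
 h_v^{-1}(Q)=\varinjlim_{N\text{ open}}h_v(y+\rho N,J_{y,\rho})^* .
\]
Here \(N\) runs through the bounded real semialgebraic neighborhoods of \(Q\), extended to \(K\). The maps are restrictions in the first limit and duals of extensions by zero in the second.

\begin{definition}
The pair \((y,\rho)\) is \emph{essential} if \(h_v^{\iota(\rho)}(\{0\})\ne0\) for some \(v\in K\).
\end{definition}

By \eqref{eq:center} and the cofinality of the neighborhood systems, this property is unchanged when \(y\) is replaced by a point \(z\) with \(z-y\prec\rho\).

\begin{lemma}[Localization]\label{lem:localization}
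If \(h_v^{\iota(\rho)}(Q)\ne0\), then \((y+\rho u,\rho)\) is essential for some \(u\in Q\).
\end{lemma}
\begin{proof}
Write \(\mathsf h=h_v^{\iota(\rho)}\). Direct limits are exact, so \(\mathsf h\) has Mayer--Vietoris sequences for pairs of compact sets. By construction it takes decreasing intersections to direct limits. We use the standard bisection argument. Among closed boxes \(\Pi\subset\R^n\), possibly degenerate, with \(\mathsf h(Q\cap\Pi)\ne0\), choose one of least dimension. If it is not a point, bisect a longest side. The common face of the two halves has zero group, so a nonzero class restricts nontrivially to one half. Repetition gives nested boxes shrinking to a point \(u\) with \(\mathsf h(Q\cap\{u\})\ne0\). Thus \(u\in Q\), and \eqref{eq:center} finishes the proof.
\end{proof}

\subsection{Critical points on spheres}
The next lemma concerns the real data at a fixed large \(t\).

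\begin{lemma}[Deformation]\label{lem:morse}
Let \(S\) be a ball or a spherical shell whose bounding spheres are transverse to \(M\). Each bounding sphere may be included in \(S\) or excluded. Let \(g\) be the sum of \(V\) and a smooth function on \(\R^n\). Suppose that on \(\overline S\cap M\cap g^{-1}[a,b]\):
\begin{enumerate}
\item \(g\) has no critical point;
\item at every critical point of the restriction of \(g\) to a bounding sphere, \(-\nabla g\) points into \(\overline S\) if that sphere is included, and out of \(\overline S\) if it is excluded.
\end{enumerate}
Then \(H(S,g;a,b)=0\).
\end{lemma}
\begin{proof}
The set \(X=\overline S\cap M\cap g^{-1}[a,b]\) is compact by \eqref{eq:proper}. Near each of its points there is a vector field which strictly decreases \(g\), points strictly inward on included spheres, and points strictly outward on excluded ones. At a boundary point where the restriction of \(g\) is not critical, one perturbs a tangential descent direction. Patch these fields by a partition of unity. Let \(X_0\) consist of the points of \(X\) on the level \(a\) or on an excluded sphere. The flow reaches \(X_0\) in a finite time, which is continuous by transversality. Hence \(X_0\) is a deformation retract of \(X\), and \(H_c^*(X\setminus X_0)=0\).
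\end{proof}

Return to \(K\). Let \(f\) be the sum of \(V\) and a polynomial of degree at most two, and fix \(y\). Define
\begin{equation}\label{eq:D}
 \DD=\{(r,\lambda):\nabla f(q)+\lambda P_q(q-y)=0
       \text{ for some }q\in M\text{ with }|q-y|=r\}.
\end{equation}
We call \(\lambda\) the \emph{multiplier} of the spherical critical point \(q\). Since \(W\cap\{|\nabla V|\le c\}\) is closed, \(\DD\) is closed over any closed interval of the radii under consideration.

\begin{lemma}[The two ends of a scale]\label{lem:ends}
Let \(J=f+\frac12\Lambda_\rho|q-y|^2\). There are a negligible \(w>0\), an active \(e\), and an interval \(I=[m_0\rho,L_0\rho]\), with \(m_0\) real and \(L_0\succ1\), such that the following hold.
\begin{enumerate}
\item[(i)] For \(r\in I\), the sphere \(|q-y|=r\) is transverse to \(M\), and every multiplier on it satisfies either \(\rho^2|\lambda-\Lambda_\rho|<w\) or \(\rho^2|\lambda-\Lambda_\rho|>e\). In the first case the critical point is called \emph{flat}.
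\item[(ii)] For each \(v\in K\) and each sufficiently large real \(m\), there is an active \(\epsilon\) such that all spherical critical points with \(|q-y|=m\rho\) and \(|J(q)-v|\le\epsilon\) are flat.
\end{enumerate}
The same statements hold with \(I=[\rho/L_0,\rho/m_0]\) and the radii \(\rho/m\).
\end{lemma}
\begin{proof}
The set \(\DD\) has no interior, since on a two-dimensional cell \eqref{eq:contact} would give \(d\lambda\wedge dr=0\). By Sard's theorem, all but finitely many spheres are transverse to \(M\), and each of these carries finitely many critical values. Thus, apart from finitely many radii, the triples \((r,\lambda,f(q))\) form finitely many \(C^1\) arcs \((r,\lambda_i(r),\phi_i(r))\). By \eqref{eq:contact}, \(\partial_r\phi_i=-r\lambda_i\).

Consider the arcs defined at \(m\rho\) for large real \(m\). By Lemma~\ref{lem:overspill}(ii), the class of \(\rho^2(\lambda_i(m\rho)-\Lambda_\rho)\) is eventually independent of \(m\). Lemma~\ref{lem:negligible}(i) gives a negligible \(w\) of larger order than the negligible ones among these quantities, and an active \(e\) of smaller order than the others. Lemma~\ref{lem:overspill}(i) then gives (i).

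Along an arc, \(J\) has derivative \(r(\Lambda_\rho-\lambda_i)\). If the arc is not flat, its values of \(J\) at two distinct large real \(m\) therefore differ by an active amount. Hence \(J-v\) is negligible on it for at most one such \(m\), which proves (ii). The argument for the radii \(\rho/m\) is identical.
\end{proof}

Apply this to \(J=J_{y,\rho}\), and fix \(v\). For sufficiently large real \(m_1<m_2\),
\begin{equation}\label{eq:shells}
 h_v(\{m_1\rho<|q-y|\le m_2\rho\},J)=0
 =h_v(\{m_1\rho\le|q-y|<m_2\rho\},J).
\end{equation}
Indeed, \(g=J+\frac12w\rho^{-2}|q-y|^2\) differs from \(J\) by a negligible perturbation and has no critical point in the closed shell. At flat points, \(-\nabla g\) points toward smaller radii. Lemma~\ref{lem:morse} gives the first equality, and replacing \(w\) by \(-w\) gives the second.

Consequently, the groups \(h_v\) of the open ball, the closed ball and the sphere of radius \(m\rho\) about \(y\) are each independent of the large real number \(m\). We call \((y,\rho)\) \emph{occupied} if, for some \(v\), the group of the open ball or of the closed ball is nonzero.

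\begin{lemma}\label{lem:occupied}
If \((y,\rho)\) is occupied, then \((z,\rho)\) is essential for some \(z\) with \(z-y\preceq\rho\).
\end{lemma}
\begin{proof}
Fix a large real \(m\). If the sphere has nonzero group, let \(Q=\{|u|=m\}\). Otherwise the open and the closed ball have isomorphic, hence nonzero, groups; let \(Q=\{|u|\le m\}\). In both cases \eqref{eq:shells} shows that the maps between the groups of the closed \(\delta\)-neighborhoods of \(Q\) are isomorphisms for small real \(\delta\), and likewise for the open neighborhoods. These groups are nonzero. For a closed shell, \eqref{eq:shells} gives the group of the sphere, and for an open shell it gives that group shifted by one degree. Thus \(h_v^{+1}(Q)\) and \(h_v^{-1}(Q)\) are both nonzero, and Lemma~\ref{lem:localization} applies.
\end{proof}

\section{Continuation between walls}\label{sec:continuation}

\begin{proposition}[Continuation]\label{prop:continuation}
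Let \((y,\rho_0)\) be essential, and let \(\rho\prec\rho_0\). If \(y\) has no wall \(r\) with \(\rho\prec r\prec\rho_0\), then \((y,\rho)\) is occupied.
\end{proposition}
\begin{proof}
Put \(f=V+y''\cdot(q-y)\), define \(\DD\) by \eqref{eq:D}, and let \(\iota,\iota_0\) be the types of \(\rho,\rho_0\). We construct one function which is negligibly close to the frozen potential at each of the two scales and has no critical point in between.

\medskip\noindent
\emph{The end intervals.}
Apply Lemma~\ref{lem:ends} to the large radii at \(\rho\) and to the small radii at \(\rho_0\). Denote the resulting bounds by \(w,e\) and \(w_0,e_0\), and use one real \(m_0\) for both. By Lemma~\ref{lem:negligible}(v), there are radii \(r_1,r_2\) in the respective intervals such that \(\rho\prec r_1\prec r_2\prec\rho_0\) and
\[
 w<-\iota\rho^2(\Lambda_{r_1}-\Lambda_\rho)<e,\qquad
 w_0<\iota_0\rho_0^2(\Lambda_{r_2}-\Lambda_{\rho_0})<e_0 .
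\]
Lemma~\ref{lem:negligible}(ii) gives
\begin{equation}\label{eq:true-path}
 r\rho_0(\Lambda_r-\Lambda_{\rho_0})\in\NN_{\rho_0}\qquad(0<r\le\rho_0).
\end{equation}
By part (i) of that lemma, we may take \(r_1/\rho\) so small that \(r_1\rho_0(\Lambda_\rho-\Lambda_{\rho_0})\in\NN_{\rho_0}\) as well. Set
\[
 \lambda_1=\Lambda_\rho-\iota w\rho^{-2},\qquad
 \lambda_2=\Lambda_{\rho_0}+\iota_0w_0\rho_0^{-2}.
\]
By Lemma~\ref{lem:ends}(i), \(\DD\) misses the horizontal segments \([m_0\rho,r_1]\times\{\lambda_1\}\) and \([r_2,\rho_0/m_0]\times\{\lambda_2\}\). It also misses the vertical segments from \((r_j,\lambda_j)\) to \((r_j,\Lambda_{r_j})\), for \(j=1,2\).

\medskip\noindent
\emph{A gap over the middle interval.}
For \(r\in[r_1,r_2]\) we have \((r,\Lambda_r)\notin\DD\), since otherwise \(r\) would be a wall by \eqref{eq:frozen}. Divide the part of \(\DD\) over this interval into \(\DD^-\) and \(\DD^+\), according to the sign of \(\lambda-\Lambda_r\).

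Suppose that a semialgebraic path \((r(\tau),\lambda(\tau))\), \(\tau\in[0,1]\subset K\), runs inside this part from \(\DD^-\) to \(\DD^+\). Let \(\operatorname{pr}\) be the nearest point map onto \([0,1]\). Theorem~\ref{thm:fixed} gives \((\tau,x)\in[0,1]\times[r_1,r_2]\) with
\[
 x=r(\tau),\qquad \tau=\operatorname{pr}\bigl(\tau+x''-\lambda(\tau)x\bigr).
\]
The signs at the endpoints exclude \(\tau=0\) and \(\tau=1\). Hence \(\lambda(\tau)=\Lambda_{r(\tau)}\), a contradiction. It follows that \(\DD^-\) and \(\DD^+\) are unions of semialgebraically connected components. In particular they are closed and semialgebraic.

Let \(G_r\) be the interval of those \(\lambda\) which lie above the fiber of \(\DD^-\) at \(r\) and below that of \(\DD^+\). It contains \(\Lambda_r\), and \(\lambda_j\in G_{r_j}\). By \eqref{eq:true-path}, \(\Lambda_r\) is bounded on \([r_1,r_2]\). So \(\DD^+\) is bounded below and \(\DD^-\) is bounded above, and the semialgebraic set \(\{(r,\lambda):\lambda\in G_r\}\) is relatively open.

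The semialgebraic function \(r\rho_0\dist(\Lambda_{\rho_0},G_r)\) takes its values in \(\NN_{\rho_0}\), again by \eqref{eq:true-path}. Its supremum is at most twice one of its values, so it also lies in \(\NN_{\rho_0}\). Choose \(w_1\in\NN_{\rho_0}\) greater than this supremum, than \(w_0\), and than \(r_1\rho_0|\lambda_1-\Lambda_{\rho_0}|\). The last quantity is negligible at \(\rho_0\) because \(\lambda_1\) lies between \(\Lambda_\rho\) and \(\Lambda_{r_1}\).

\medskip\noindent
\emph{The interpolating function.}
The properties of the gap transfer to each large real \(t\). There a partition of unity gives a smooth function \(\lambda(r)\) on \([0,\rho_0/m_0]\) which equals \(\lambda_1\) for \(r\le r_1\), lies in \(G_r\) on \([r_1,r_2]\), equals \(\lambda_2\) for \(r\ge r_2\), and satisfies \(r\rho_0|\lambda(r)-\Lambda_{\rho_0}|<w_1\). Define
\[
 g(q)=f(q)+\int_0^{|q-y|}\lambda(r)\,r\,dr .
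\]
Then \(|g-J_{y,\rho_0}|\le w_1\). For \(|q-y|\le r_1\), the function \(g\) is semialgebraic over \(K\) and equals
\[
 J_{y,\rho}-\tfrac12\iota w\rho^{-2}|q-y|^2 .
\]
The graph of \(\lambda(r)\) avoids \(\DD\) for \(r\ge m_0\rho\). Hence all critical points of \(g\) lie in \(|q-y|<m_0\rho\), and its critical values form a finite subset of \(K\). Let \(v_1,\ldots,v_N\) represent their classes modulo \(\NN_\rho\).

\medskip\noindent
\emph{Comparison of the cohomology.}
Let \(v\) be a level at which \((y,\rho_0)\) is essential. For a large real \(m\), let \(B_0\) be the ball of radius \(\rho_0/m\) about \(y\), taken closed if \(\iota_0=+1\) and open if \(\iota_0=-1\). Then \(h_v(B_0,J_{y,\rho_0})\ne0\). By \eqref{eq:interleave},
\begin{equation}\label{eq:top}
 H(B_0,g;v-\epsilon_0,v+\epsilon_0)\ne0
\end{equation}
for all small \(\epsilon_0\) active at \(\rho_0\). By Lemma~\ref{lem:ends}(ii), we may assume that all spherical critical points on \(\partial B_0\) with \(|g-v|\le\epsilon_0\) are flat. At such a point, with multiplier \(\lambda\),
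\[
 \nabla g=(\lambda_2-\lambda)P_q(q-y),
\]
and \(\lambda_2-\lambda\) has the sign \(\iota_0\). This is the boundary condition of Lemma~\ref{lem:morse} for \(B_0\). Since \(\NN_\rho\subset\NN_{\rho_0}\), we can multiply \(\epsilon_0\) by a real number less than one so that neither of \(v\pm\epsilon_0\) is congruent to any \(v_i\) modulo \(\NN_\rho\).

Suppose that \((y,\rho)\) is not occupied. Choose a large real \(m_1\), and then a small \(\epsilon\) active at \(\rho\), with the following properties.
\begin{enumerate}
\item The intervals \(I_i=(v_i-\epsilon,v_i+\epsilon]\) have disjoint closures which avoid \(v\pm\epsilon_0\).
\item The open and the closed ball of radius \(m_1\rho\) about \(y\) both have \(H(\,\cdot\,,g;v_i-\epsilon,v_i+\epsilon)=0\) for every \(i\).
\item All spherical critical points at radius \(m_1\rho\) with \(|g-v_i|\le\epsilon\) for some \(i\) are flat.
\end{enumerate}
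Partition \((v-\epsilon_0,v+\epsilon_0]\) into some of the \(I_i\) and complementary half-open intervals. The closures of the latter contain no critical value, so they contribute zero by Lemma~\ref{lem:morse}. Over \(I_i\), split \(B_0\) into the ball of radius \(m_1\rho\) and a shell. At all flat points of the dividing sphere, the radial component of \(\nabla g\) has the same sign \(-\iota\). We can therefore assign that sphere to the ball or to the shell so that Lemma~\ref{lem:morse} applies to the shell. The ball contributes zero in either case. The exact sequences now show that the group in \eqref{eq:top} vanishes, a contradiction.
\end{proof}

\begin{lemma}[Persistence of critical points]\label{lem:persistence}
In the situation of Proposition~\ref{prop:continuation}, suppose also that \(\rho\) is not a wall of \(y\). If \(g-J_{y,\rho}\) is a constant plus a negligible perturbation, then \(g\) has a critical point \(q\) with \(q-y\prec\rho\).
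\end{lemma}
\begin{proof}
We may omit the constant. By \eqref{eq:frozen}, a critical point of \(g\) with \(q-y\preceq\rho\) is a \(\rho\)-quasi-solution, and hence satisfies \(q-y\prec\rho\). Suppose that there is none. Apply Lemma~\ref{lem:ends} with \(J=g\). A flat point at radius \(m\rho\), with \(m\) real, would also be a \(\rho\)-quasi-solution, so there are no such points. For every \(v\), Lemmas~\ref{lem:ends}(ii) and~\ref{lem:morse} then give \(h_v(B,g)=0\) for the open and the closed balls \(B\) of large radius \(m\rho\). The same holds for \(J_{y,\rho}\), contrary to Proposition~\ref{prop:continuation}.
\end{proof}

\section{Realization of essential pairs}\label{sec:realization}

\begin{theorem}[Realization]\label{thm:realization}
Let \(Q\subset\R^n\) be compact, and let \((a_*,\rho_*)\) be a pair such that \eqref{eq:proper} holds for \(W=a_*+\rho_*N\), where \(N\) is a compact real semialgebraic neighborhood of \(Q\). Suppose that this pair has \(h_v^{\iota(\rho_*)}(Q)\ne0\) for some \(v\in K\). Then there is \(q\in M\subset K^n\) such that
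\[
 P_qq''=-\nabla V(q),\qquad \lim_{t\to\infty}\frac{q-a_*}{\rho_*}\in Q .
\]
\end{theorem}
\begin{proof}
Lemma~\ref{lem:localization} gives an essential pair \((y_*,\rho_*)\) with \(y_*=a_*+\rho_*u\) and \(u\in Q\). It suffices to find a solution with \(q-y_*\prec\rho_*\). All centers below are within \(o(\rho_*)\) of \(y_*\), so the balls used lie in \(W\).

\medskip\noindent
\emph{Passing the last branching.}
Consider the essential pairs \((y,\rho)\) with \(y-y_*\prec\rho_*\) and \(\rho\preceq\rho_*\). The \emph{depth} of such a pair is the number of walls \(r\) of \(y\) with \(\rho\preceq r\prec\rho_*\). By Proposition~\ref{prop:walls}, there is a pair \((y_0,\rho_0)\) of maximal depth. We claim:
\begin{equation}\label{eq:no-branching}
 \begin{gathered}
 \text{if }\rho\prec\rho_0\text{ and }z\text{ is a }\rho\text{-quasi-solution with }z-y_0\prec\rho_0,\\
 \text{then }z\text{ has no wall }r\text{ with }\rho\preceq r\prec\rho_0 .
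 \end{gathered}
\end{equation}
Otherwise let \(r\) be the largest such wall. The pair \((z,\rho_0)\) is essential, so Proposition~\ref{prop:continuation} and Lemma~\ref{lem:occupied} give an essential pair \((\tilde z,r)\) with \(\tilde z-z\preceq r\). Now \(z\) is an \(r\)-quasi-solution, and there is another one at distance \(\asymp r\) from it. At least one of the two is at distance \(\asymp r\) from \(\tilde z\). Thus \(r\) is a wall of \(\tilde z\). Every wall \(\succeq\rho_0\) of \(y_0\) is also a wall of \(\tilde z\), because \(\tilde z-y_0\prec\rho_0\). So \((\tilde z,r)\) has greater depth than \((y_0,\rho_0)\), which proves the claim.

\medskip\noindent
\emph{The fixed point problem.}
Choose \(\rho_1\prec\rho_0\) such that \(y_0\) has no wall \(r\) with \(\rho_1\preceq r\prec\rho_0\). Let \(A\) be the closed ball of radius \(\rho_1\) about \(y_0\), let \(\operatorname{pr}\) be the nearest point map onto \(A\), and put \(B=A\times[0,2\rho_1]\). For \(\xi=(a,\rho,b,\beta)\in B\times K^n\times K\) define
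\[
 Z(\xi)=\bigl\{z=a+\rho u\in M:\ |u|\le1,\ \nabla V(z)+P_z(b+\beta u)=0\bigr\}.
\]
This set-valued map is semialgebraic and has closed graph, including at \(\rho=0\). If \(\rho>0\), then \(Z(\xi)\) is the set of critical points, in the ball \(|q-a|\le\rho\), of
\begin{equation}\label{eq:trial}
 V(q)+b\cdot(q-a)+\frac{\beta}{2\rho}|q-a|^2 .
\end{equation}
Let \(\mathcal C\) be the closure of \(\{\xi:Z(\xi)=\emptyset\}\). Define \(T(\xi)\subset B\) as the convex hull of the points \((\operatorname{pr}z,0)\), \(z\in Z(\xi)\), together with the point \((a,2\rho_1)\) if \(\xi\in\mathcal C\). It is nonempty. By Carath\'eodory's theorem, its graph is closed and semialgebraic. Theorem~\ref{thm:fixed} gives \((a,\rho)\in T(\xi)\) with \(\xi=(a,\rho,a'',\rho'')\).

\medskip\noindent
\emph{The scale of the fixed point is zero.}
Suppose that \(\rho>0\). Then \((a,2\rho_1)\) has positive weight in the convex combination, so \(\xi\in\mathcal C\). At \(\xi\), the function \eqref{eq:trial} is \(J_{a,\rho}\). We find a center \(y\) such that
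\begin{equation}\label{eq:good-center}
 |y-a|\le\rho/2,\qquad (y,\rho_0)\text{ is essential},\qquad
 y\text{ has no wall }r\text{ with }\rho\preceq r\prec\rho_0 .
\end{equation}
If \(\rho=2\rho_1\), take \(y=y_0\). If \(\rho<2\rho_1\), then \(a\) is a convex combination of points \(\operatorname{pr}z\) with \(z\in Z(\xi)\). By \eqref{eq:frozen}, each such \(z\) is a \(\rho\)-quasi-solution, and therefore a \(\rho_1\)-quasi-solution. Since \(\rho_1\) is not a wall of \(y_0\), we get \(z-y_0\prec\rho_1\), and so \(\operatorname{pr}z=z\). By \eqref{eq:no-branching}, any two of these points differ by \(o(\rho)\). Hence each of them is within \(o(\rho)\) of \(a\) and can serve as \(y\).

For all parameters sufficiently close to \(\xi\), the function \eqref{eq:trial} differs from \(J_{y,\rho}\) by a constant plus a negligible perturbation, by \eqref{eq:center}. Lemma~\ref{lem:persistence} gives it a critical point within \(o(\rho)\) of \(y\). By \eqref{eq:good-center}, this point lies in the ball defining \(Z\). Thus \(Z\) is nonempty on a neighborhood of \(\xi\), contrary to \(\xi\in\mathcal C\).

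Therefore \(\rho=0\), and \(Z(\xi)\ne\emptyset\). Since \(\rho''=0\), this says that \(a\in M\) and \(\nabla V(a)+P_aa''=0\). Finally, \(a-y_*\prec\rho_*\).
\end{proof}

\section{Escaping motions in the original system}\label{sec:proof}

We return to the real data \(M,U\) of the introduction.

\subsection{The radial model}
Write \(q=(q_T,q_N)\in\R^k\times\R^{n-k}\), with \(0\le k<n\). We treat two situations together.
\begin{enumerate}
\item[(\(\infty\))] Here \(k=0\), \(\pi(q)=r=|q|\), \(\Omega=\{r>1/\delta\}\) and \(\varepsilon=1/r\).
\item[(0)] Here \(\pi=(z,r)\) is a continuous semialgebraic map on a small ball about \(0\), with
\[
 z=q_T+O(|q|^2),\qquad r=|q_N|+O(|q|^2).
\]
We put \(\Omega=\{|z|<\delta,\ 0<r<\delta\}\) and \(\varepsilon=|z|+r\).
\end{enumerate}

\begin{proposition}\label{prop:radial}
Suppose that the sublevel sets of \(U\) are relatively closed in \(\pi^{-1}(\Omega)\). Suppose that the minimum \(\mu\) of \(U\) on the fibers of \(\pi\) is attained along a continuous semialgebraic section over \(\Omega\), and that
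\[
 \mu=-\alpha r^p\bigl(1+O(\varepsilon^c)\bigr),\qquad \alpha>0,\quad 0<c\le1,
\]
where \(k=0\) or \(p\le0\). Let \(R>0\) solve \(\dot R^2=2\alpha R^p\) and tend, as \(t\uparrow t_*\), to \(\infty\) in the first situation and to \(0\) in the second. Then some motion satisfies the conclusions of Theorem~\ref{thm:rate}.
\end{proposition}
\begin{proof}
If \(t_*=+\infty\), put \(V=U\), \(\rho=R\) and \(E=R^p\). If \(t_*\) is finite, take \(t_*=0\) and use the new time \(\tau=-1/t\to+\infty\). The substitution \(x=\tau q\) gives \(\ddot q=\tau^3d^2x/d\tau^2\). It turns \eqref{eq:newton} into the same equation on the manifold \(\tau M\), with potential \(V(x)=\tau^{-2}U(x/\tau)\). In this case put \(\rho=\tau R\) and \(E=\tau^{-2}R^p\). In the first case write \(\tau=t\). Let \(K\) be a maximal Hardy field in the variable \(\tau\). Since \(\ddot R=\alpha pR^{p-1}\), in both cases
\[
 J_{0,\rho}(\rho u)=E\Bigl(R^{-p}U(Ru)+\frac{\alpha p}2|u|^2\Bigr).
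\]

Put \(\theta=\min(R,1/R)^c\). If \(p\ne2\), then \(\rho\asymp\tau^b\) for some \(b\), \(E\asymp\tau^{2b-2}\), and \(\theta\) is comparable to a negative power of \(\tau\). Moreover \(\tau^{-1}\preceq\sigma E\preceq\tau^{-1}\log\tau\). If \(p=2\), then \(\sigma E\asymp1\) and \(\theta\) decays exponentially. In every case \(E\) is active and \(\theta E\) is negligible at \(\rho\).

Let \(Q=\{u:u_T=0,\ |u_N|=1\}\) and \(\pi_R(u)=\pi(Ru)/R\). Condition \eqref{eq:proper} holds over a real neighborhood of \(Q\). The preimages under \(\pi_R\) of small real discs about \((0,1)\in\R^{k+1}\) are cofinal with the real neighborhoods of \(Q\). On them \(|u|^2=|\pi_R(u)|^2+O(\theta)\). Replacing \(|u|^2\) by \(|\pi_R(u)|^2\) therefore changes \(J_{0,\rho}\) by a negligible amount. Call the new function \(\tilde J\). Its minimum on the fiber of \(\pi_R\) over \((\zeta,\varrho)\) is
\[
 \Psi=E\psi+O(\theta E),\qquad
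 \psi(\zeta,\varrho)=\frac{\alpha p}2(|\zeta|^2+\varrho^2)-\alpha\varrho^p .
\]

The map \(\pi_R\) sends each sublevel set of \(\tilde J\) properly onto the corresponding sublevel set of \(\Psi\), and the minimizing section is a right inverse. Hence the group \(h_v\) of \(\Psi\) on a small open or closed disc is a direct summand of the group of \(\tilde J\) on its preimage. This splitting is natural in the disc. By \eqref{eq:interleave}, we may replace \(\Psi\) by \(E\psi\).

Take \(v=E\psi(0,1)\). If \(p=0\), or if \(p=2\) and \(k=0\), then \(\psi\) is constant, and the group is the compactly supported cohomology of the disc. In the remaining cases \((0,1)\) is a nondegenerate maximum or minimum of \(\psi\), since the Hessian there is diagonal with entries \(\alpha p\) in the variables \(\zeta\) and \(\alpha p(2-p)\) in \(\varrho\). The group is then that of a small open or closed cell inside the disc. In all cases it is one-dimensional, and the transition maps are isomorphisms. Thus \(h_v^{+1}(Q)\) and \(h_v^{-1}(Q)\) are nonzero.

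Theorem~\ref{thm:realization} gives a solution with coordinates in \(K\). It is a real solution for large \(\tau\), and yields a motion with \(q/R\to u\in Q\). Since \(t\), \(q\) and \(\dot q\) have coordinates in the real closed field \(K\), every semialgebraic function of them has constant sign near \(t_*\). The coordinates of \(\dot q/\dot R\) have limits, which equal those of \(u\) by l'H\^opital's rule.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem~\ref{thm:rate}]
By \eqref{eq:barrier}, the sublevel sets of \(U\) are closed in \(\R^n\). An unbounded one meets every large sphere, so the minimum in \eqref{eq:mu} is attained. A semialgebraic choice of minimizers is continuous for large \(r\), and \(\mu\) has a Puiseux expansion at infinity. Apply Proposition~\ref{prop:radial} in situation \((\infty)\).
\end{proof}

\begin{lemma}[Collision]\label{lem:collision}
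If \eqref{eq:barrier} fails, some motion tends to a point of \(\overline M\setminus M\) in finite time.
\end{lemma}
\begin{proof}
Let \(S\) be the nonempty semialgebraic set of points of \(\overline M\setminus M\) at which \(\liminf U<+\infty\), and let \(k=\dim S<n\). Restrict to an open ball in which \(S\) is a closed analytic submanifold of dimension \(k\). Off \(S\), the sublevel sets of \(U\) are relatively closed. By Baire's theorem, an open part of \(S\) lies in the closure of one sublevel set. After shrinking the ball and subtracting a constant from \(U\), we have \(S\subset\overline{\{U\le-1\}}\).

Near \(S\), let \(\pi(q)=(z,r)\), where \(z\) is the nearest point of \(S\) and \(r=|q-z|\). The semialgebraic set \(\pi(\{U\le-1\})\) accumulates at every point of \(S\times\{0\}\). Its boundary in \(\{r>0\}\) has dimension at most \(k\), so the closure of that boundary meets \(S\times\{0\}\) in dimension less than \(k\). The same dimension count applies to the discontinuities of a semialgebraic choice of minimizers of \(U\) on the fibers of \(\pi\). Hence, for \(z\) near a generic point \(q_0\in S\) and all small \(r>0\), the fiber minimum satisfies \(\mu\le-1\) and is attained along a continuous semialgebraic section. By Puiseux's theorem with parameters we may also assume that
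\[
 \mu(z,r)=-\alpha(z)r^p(1+O(r^c)),
\]
with \(\alpha\) analytic and positive. Necessarily \(p\le0\).

Move \(q_0\) to the origin, rotate \(T_{q_0}S\) to \(\R^k\), and use \(q_T\) as a coordinate on \(S\). We are now in situation (0) of Proposition~\ref{prop:radial}. Since \(p\le0\), the model solution \(R\) reaches zero in finite time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The energy \(\frac12|\dot q|^2+U(q)\) is constant along a motion, which gives sufficiency in (a). Under \eqref{eq:quadratic} it also gives \(|\dot q|\le C_1(1+|q|)\), so position and velocity are bounded on bounded time intervals. Under \eqref{eq:barrier}, bounded parts of sublevel sets have compact closure in \(M\). This gives sufficiency in (b).

If \eqref{eq:barrier} fails, Lemma~\ref{lem:collision} gives a motion which leaves every compact subset of \(M\) in finite time, so both dynamical properties fail. Assume therefore that \eqref{eq:barrier} holds. Then the sublevel sets are closed, and \(U\) is bounded below on bounded sets. If some sublevel set is not compact, it is unbounded, and Theorem~\ref{thm:rate} gives a motion tending to infinity. This proves necessity in (a). If \eqref{eq:quadratic} fails, then \eqref{eq:mu} holds with \(p>2\). In that case \(t_*\) is finite, and the motion of Theorem~\ref{thm:rate} does not extend past \(t_*\). This proves necessity in (b).
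\end{proof}

\begin{remark}\label{rem:local}
Let \(0\in M\) be a critical point of \(U\) which is not a local minimum, with \(U(0)=0\). Situation (0) applies with \(k=0\) and \(p\ge2\), and gives a nonconstant motion tending to the equilibrium as \(t\to+\infty\). This is the conclusion of \cite{Yuan} for semialgebraic data. All scales in that application have type \(+1\). In Theorem~\ref{thm:rate} the initial scale has type \(-1\).
\end{remark}

\section{A narrowing annular valley}\label{sec:example}

On \(\R^3\), consider
\[
 U(x,y,z)=x^6\bigl(x^2(y^2+z^2)-1\bigr)^2-x^4 .
\]
Its leading homogeneous part \(x^{10}(y^2+z^2)^2\) is nonnegative. The potential is bounded below on every line through the origin: it vanishes on the plane \(x=0\), equals \(x^6-x^4\) on the \(x\)-axis, and tends to \(+\infty\) on all other lines. On the surface \(x^2(y^2+z^2)=1\), however, \(U=-x^4\). Since \(U\ge-|q|^4\) everywhere, \(\mu(r)\sim-r^4\).

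The region \(\{U<-|q|^3\}\) meets each large sphere in two thin annuli around the \(x\)-axis. Their Euler characteristic is zero, while their cohomology is not. Theorem~\ref{thm:rate} gives a motion with
\[
 |q(t)|\sim\frac1{\sqrt2\,(t_*-t)} .
\]
The rotational symmetry plays no role. For every invertible matrix \(A\) and every polynomial \(P\) of degree at most three, the potential \(U(Aq)+P(q)\) violates \eqref{eq:quadratic}, so its Newton flow is incomplete.

\end{document}
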